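# Zeros and Algorithms for Random Tensor Networks of Constant Bond Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

Contracting a two-dimensional tensor network exactly is #P-hard, even when the tensors are random. We show that approximate contraction is easy on average. For Gaussian random projected entangled pair states (PEPS) on the square lattice, we give a deterministic fully polynomial approximation scheme for the norm and for local observables. It covers every physical dimension $p\ge2$ and bond dimension $D$, apart from finitely many pairs $(p,D)$. We obtain the same guarantee for networks of bond dimension $d$ whose entries have mean $\lambda/d$, for every $\lambda>1$ and every sufficiently large constant $d$. The earlier rigorous results known to us for these ensembles need dimensions that grow with the size of the system. Our proof combines Jensen's formula with a second moment calculation. We apply both locally, because at constant bond dimension there is provably no zero-free disk.

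## 1 Introduction

We consider *tensor networks*, a standard compressed description of quantum many-body states and of partition functions with complex weights. Let $G=(V,E)$ be a connected simple graph on $n\ge2$ vertices. Write $E_v$ for the set of edges at $v$, and $\alpha_v$ for the restriction of an edge labeling $\alpha$ to $E_v$. Our main example is the *square lattice*, by which we mean the $N\times N$ grid or torus, with $N\ge3$ and $n=N^2$. We treat two ensembles.

A *random PEPS* with physical dimension $p$ and bond dimension $D$ is the vector $\Psi\in(\mathbb C^p)^{\otimes V}$ with coordinates
$$\Psi(x)=\sum_{\alpha\in[D]^E}\ \prod_{v\in V}T_v(x_v,\alpha_v),\qquad x\in[p]^V,$$
where all entries of all the tensors $T_v$ are independent standard complex Gaussians.

A *biased network* with bond dimension $d$ has the value
$$\chi=\sum_{\alpha\in[d]^E}\ \prod_{v\in V}\bigl(\mu_v+W_v(\alpha_v)\bigr),$$
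where the entries of the $W_v$ are independent standard complex Gaussians and the means $\mu_v\in\mathbb C$ are given. We say that the *bias is at least $\lambda$* if $|\mu_v|\ge\lambda d^{-\deg(v)/4}$ for all $v$. On the torus this reads $|\mu_v|\ge\lambda/d$.

Given the tensors, an accuracy $\eta\in(0,1)$ and a failure probability $\delta\in(0,1)$, there are two basic tasks.

- **Contraction:** output $\|\Psi\|^2$, or $\chi$, with relative error at most $\eta$.
- **Local observables:** for a fixed Hermitian $O$ with $\|O\|\le1$ acting on $k$ sites, output $\langle O\rangle=\langle\Psi|O|\Psi\rangle/\|\Psi\|^2$ with additive error at most $\eta$.

In both cases the answer must be correct with probability at least $1-\delta$ over the tensors.

Haferkamp, Hangleiter, Eisert and Gluza [HHEG20] proved that these tasks are #P-hard for random PEPS at exponential precision. Their result leaves open inverse-polynomial precision, which is what numerical work needs. Replica calculations and experiments predict that this version is easy [GSH+24], and that biased networks become easy at mean $1/d$ [CJHS25]. The main rigorous evidence is a quasipolynomial-time algorithm for biased networks with $d\gtrsim n$ [JCSH25]. We make two contributions.

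1. We prove the predicted tractability for all sufficiently large *constant* dimensions, with polynomial running time. For biased networks we reach the predicted threshold $\lambda=1$ from above.

2. We develop a local method that shares two ingredients with that of Bencs, Huang, Lee, Liu and Regts [BHL+25], who combined Jensen's formula with a reweighted second moment to exclude zeros of spin glass partition functions. Our method tolerates a positive density of zeros.

### 1.1 Main Results

Running times count arithmetic operations and comparisons.

**Theorem 1.1 (Algorithms for PEPS).** *There is a universal constant $K$ with the following property. Consider a random PEPS on the square lattice with $p\ge2$ and $K\le pD\le2^{\sqrt n}$. A deterministic algorithm solves the contraction problem in time $(npD/(\eta\delta))^{C}$, where $C$ is universal. The same holds for $k$-site observables, with $C$ depending only on $k$.*

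In particular, the theorem covers qubits ($p=2$) at every large constant bond dimension, on arbitrarily large lattices.

**Theorem 1.2 (Algorithms for biased networks).** *For every $\lambda>1$ there are $d_0$ and $C$ with the following property. Consider a network on the square lattice with bias at least $\lambda$ and $d_0\le d\le2^{\sqrt n}$. A deterministic algorithm solves the contraction problem in time $(nd/(\eta\delta))^C$.*

This improves on [JCSH25] both in the range of $d$ and in the running time. The method is not tied to two dimensions.

**Theorem 1.3 (General graphs).** *Fix $\Delta$. On graphs of maximum degree $\Delta$, there are deterministic algorithms running in time polynomial in $n/(\eta\delta)$ for*

*(a) contraction of networks with bias at least $\lambda$, for any fixed $\lambda>1$ and $d\ge d_0(\lambda)$;*

*(b) contraction and $k$-site observables of random PEPS, for any fixed $k$, $D$ and $p\ge p_0(\Delta)$.*

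The algorithms rest on a locality estimate, which also shows that random PEPS have a finite correlation length.

**Theorem 1.4 (Decay of correlations).** *For every $\Delta$ there are $K,C,c>0$ with the following property. Consider a random PEPS with $p\ge2$ and $pD\ge K$ on a graph of maximum degree $\Delta$. Let $O_1,O_2$ be Hermitian operators of norm at most $1$, whose supports have total size $k$ and lie at distance $r\ge2$. Then*
$$\mathbb E\,\bigl|\langle O_1O_2\rangle-\langle O_1\rangle\langle O_2\rangle\bigr|\le(pD)^{Ck}e^{-cr}.$$
*On the square lattice, $e^{-cr}$ can be replaced by $(pD)^{-cr}+e^{-cn}$.*

Our last result explains why we do not truncate a Taylor series. On the torus, set $\mu_v=1/(zd)$ for all $v$, and let $Z(z)=\chi/\mathbb E\chi$. This is a polynomial in $z$ with $Z(0)=1$, and bias greater than $1$ corresponds to $|z|<1$.

**Theorem 1.5 (Zeros).** *For every fixed $d\ge2$ and $r>0$ there is $c>0$ such that, with probability $1-O(1/n)$, the polynomial $Z$ has at least $cn$ zeros in the disk $|z|<r$.*

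### 1.2 Comparison with Other Thresholds

Two other thresholds put these results in context.

- **Second moment threshold.** We expand each network around its mean, as a sum over the set $S$ of vertices that contribute their fluctuating part. When the bias is exactly $\lambda$, the term $S=V$ has second moment $\lambda^{-2n}$ relative to the term $S=\emptyset$. The expansion therefore changes character at $\lambda=1$, which is where [CJHS25] observe a transition. For PEPS the role of $\lambda$ is played by $\sqrt p$. The borderline case $p=1$ is the squared modulus of a network with no bias at all. We prove no hardness result for $\lambda\le1$.

- **Injectivity threshold.** A tensor of degree four can be injective only if $p\ge D^4$. Worst-case algorithms are known when every tensor is close to an isometry [HWM25]. Theorem 1.1 applies far below this threshold. Even above it, a large random PEPS with constant $p$ and $D\ge2$ contains a positive density of badly conditioned tensors.

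### 1.3 Prior Work

**Complexity of PEPS.** Worst-case hardness is due to Schuch, Wolf, Verstraete and Cirac [SWVC07]. Schwarz, Buerschaper and Eisert [SBE17] approximate local observables by contracting a patch, under a spectral gap assumption. Our square lattice algorithm also contracts patches, and needs no such assumption. Midha and Zhang [MZ25] prove convergence of cluster corrections to belief propagation, assuming that all loop weights decay uniformly.

**Random tensor networks.** The expression of second moments as Ising partition functions goes back to Hayden et al. [HNQ+16]. Lancien and Pérez-García [LP22] prove decay of correlations for translation-invariant random PEPS whose dimensions grow polynomially with the system. The work closest to ours is that of Jiang, Chen, Schuch and Hangleiter [JCSH25]. They bound the number of zeros of $Z(z)$ by Jensen's formula and the Ising second moment, and then apply Barvinok's interpolation method [Bar16].

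**Zeros on average.** Eldar and Mehraban [EM18] brought Jensen's formula to average-case counting, and [BHL+25] added reweighting. This approach has since been applied to permanents [KL26] and random regular graphs [BHL+26, CWZ26]. Polynomial running times for mean-field models appear in [HLMM26, SZ26]. The interpolation algorithms in this line need a region with few or no zeros.

**Rare regions.** We take from Aizenman and Molchanov [AM93] the strategy of bounding fractional moments, with small denominators controlled by averaging over one random variable at a time. Our recursion is a block version of the self-avoiding walk expansions in [SS05, Wei06]. For positive weights, rare regions were handled by percolation arguments in [vDKP95, HLP+23]. In our setting the weights are signed or complex, and partition functions can nearly vanish.

## 2 Techniques and Overview of the Paper

### 2.1 Jensen's Formula and the Second Moment

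For $S\subseteq V$, let $S^+$ be $S$ together with its neighbors, and let $\partial S$ be the set of edges leaving $S$. We first put both ensembles in a common form.

For a biased network, let $X_v=W_v/\mu_v$. With $\alpha$ uniform on $[d]^E$, define
$$Z(\Lambda)=\mathbb E_\alpha\prod_{v\in\Lambda}\bigl(1+X_v(\alpha_v)\bigr),\qquad w(S)=\mathbb E_\alpha\prod_{v\in S}X_v(\alpha_v).$$
Then $\chi=d^{|E|}\bigl(\prod_v\mu_v\bigr)Z(V)$.

For a PEPS, give each vertex one copy of $\mathbb C^D$, called a *leg*, for each incident edge. Let $\Phi$ be the unit vector that places a maximally entangled state on the two legs of every edge. View $T_v$ as a linear map from the legs of $v$ to $\mathbb C^p$, and put $K_v=T_v^*T_v/p$ and $X_v=K_v-I$. Subscripting by a set denotes a tensor product, as in $K_\Lambda=\bigotimes_{v\in\Lambda}K_v$. Define
$$Z(\Lambda)=\langle\Phi|K_\Lambda|\Phi\rangle,\qquad w(S)=\langle\Phi|X_S|\Phi\rangle.$$
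Then $\|\Psi\|^2=D^{|E|}p^nZ(V)$.

In both cases the $X_v$ are independent and centered. The weight $w(S)$ depends only on $(X_v)_{v\in S}$ and is linear in each of them. Moreover,
$$Z(\Lambda)=\sum_{S\subseteq\Lambda}w(S),\qquad w(\emptyset)=1,\qquad w(S\cup S')=w(S)w(S')\ \text{ if }S'\cap S^+=\emptyset.\tag{2.1}$$

**Theorem 2.1 (Jensen's formula).** *If $f$ is a polynomial with $f(0)\ne0$, $r>0$, and $\theta$ is uniform on $[0,2\pi]$, then*
$$\mathbb E_\theta\log|f(re^{i\theta})|=\log|f(0)|+\sum_{f(\omega)=0,\ |\omega|<r}\log\frac r{|\omega|}.$$

In [BHL+25] the left side is bounded through a second moment, which turns out to be a bounded Curie–Weiss partition function. An analytic reweighting factor then reduces the bound to $o(1)$. For the polynomial of Theorem 1.5, the calculation in Section 4 gives an Ising partition function instead:
$$\mathbb E|Z(z)|^2=\sum_{S\subseteq V}|z|^{2|S|}d^{-|\partial S|/2}.\tag{2.2}$$
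For constant $d$ this is exponentially large in $n$. No analytic reweighting can repair the argument, since it cannot remove the zeros found in Theorem 1.5.

### 2.2 Reweighting by the Rest of the Network

We reweight $Z(\Lambda)$ by dividing it by the partition function of the same network with a few tensors replaced by their means. That is, we study
$$\rho(\Lambda,A)=\frac{Z(\Lambda\setminus A)}{Z(\Lambda)},\qquad A\subseteq\Lambda.$$
Our goal is to show that this ratio is nearly determined by the tensors close to $A$. The effect of distant tensors is a sum of products of weights $w(S)$ and of other ratios. We bound a small power $\sigma$ of each product in expectation, using two estimates.

- The second moment shows that a set $S$ gains a factor $\lambda^{-\sigma}$ per vertex and $d^{-\sigma/4}$ per boundary edge.
- Jensen's formula, applied to the phase of a single tensor, shows that inserting that tensor does not decrease $\log|Z|$ on average. As a result, the ratios lose only $e^{O(\sigma^2)}$ per vertex.

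For small $\sigma$ the gain beats the loss, however close $\lambda$ is to $1$. The boundary factor pays for the number of sets. For PEPS on the square lattice, positivity takes the place of the phase average.

Section 3 proves the locality estimate from two inputs, which are established in Sections 4 and 5. Section 6 contains the algorithms and the proof of Theorem 1.4. Theorem 1.5 is proved in Section 5.3.

### 2.3 Preliminaries

Constants $c,C$ may change from line to line. We often use $|\sum_ia_i|^s\le\sum_i|a_i|^s$ for $0<s\le1$. The following count is a standard percolation argument.

**Lemma 2.2.** *For $0<a<1$ and $v\in V$, we have $\sum_{\gamma\ni v}a^{|\gamma|}(1-a)^{|\partial\gamma|}\le1$, where the sum is over connected vertex sets.*

*Proof.* Declare each vertex open independently with probability $a$. The open cluster of $v$ equals $\gamma$ with probability $a^{|\gamma|}(1-a)^{|\gamma^+\setminus\gamma|}$, and $|\gamma^+\setminus\gamma|\le|\partial\gamma|$. ∎

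## 3 Locality of the Reweighted Partition Function

All $Z(\Lambda)$ are almost surely nonzero, by Proposition 3.3 below.

### 3.1 A Recursion for the Ratios

For $A\subseteq\Lambda$, let $\mathcal S(\Lambda,A)$ be the family of sets $S\subseteq\Lambda$ all of whose connected components meet $A$. It includes $\emptyset$. Every subset of $\Lambda$ splits uniquely into a member $S$ of this family and an arbitrary subset of $\Lambda\setminus(A\cup S^+)$. Hence (2.1) gives
$$Z(\Lambda)=\sum_{S\in\mathcal S(\Lambda,A)}w(S)\,Z\bigl(\Lambda\setminus(A\cup S^+)\bigr).\tag{3.1}$$

Fix a *root* $(\Lambda_0,A_0)$ with $\emptyset\ne A_0\subseteq\Lambda_0$. A *path* is a possibly empty sequence $\pi=(S_0,\dots,S_{k-1})$ of nonempty sets such that
$$S_j\in\mathcal S(\Lambda_j,A_j),\qquad\Lambda_{j+1}=\Lambda_j\setminus A_j,\qquad A_{j+1}=S_j^+\cap\Lambda_{j+1}.$$
We write $(\Lambda_\pi,A_\pi)=(\Lambda_k,A_k)$ and $\rho_\pi=\rho(\Lambda_\pi,A_\pi)$. The extension of $\pi$ by a set $S$ is denoted $\pi S$. Paths form a finite tree. Along any path the sets $A_j$ are disjoint, and
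$$S_j\subseteq A_j\cup A_{j+1},\qquad|A_{j+1}|\le|S_j|+|\partial S_j|.\tag{3.2}$$
In particular, $S_j$ and $S_{j'}$ are disjoint whenever $j'\ge j+2$.

Dividing (3.1) by $Z(\Lambda\setminus A)$ gives
$$\frac1{\rho_\pi}=1+\sum_{S:\ \pi S\text{ is a path}}w(S)\rho_{\pi S}.\tag{3.3}$$

A *truncation* is a nonempty set $\mathcal T$ of paths that is closed under taking prefixes. It defines approximations $\hat\rho_\pi$ for $\pi\in\mathcal T$, starting from the leaves, by
$$\frac1{\hat\rho_\pi}=1+\sum_{S:\ \pi S\in\mathcal T}w(S)\hat\rho_{\pi S}.\tag{3.4}$$
Both $\rho_\pi$ and $\hat\rho_\pi$ depend only on the tensors in $\Lambda_\pi$. An *exit path* is a path outside $\mathcal T$ whose parent lies in $\mathcal T$.

For $B\supseteq A_0$, let $\mathcal T_B$ consist of the paths all of whose sets lie in $B$. For this truncation, (3.4) is the exact recursion for the weights $w(S)\mathbf 1\{S\subseteq B\}$. Therefore
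$$\hat\rho_\pi=\frac{Z((\Lambda_\pi\setminus A_\pi)\cap B)}{Z(\Lambda_\pi\cap B)}.\tag{3.5}$$
The full tree is $\mathcal T_V$.

Observables change only the first step of the recursion. Let $O$ be Hermitian, act on $A_0$ and have norm at most $1$. Put
$$K^O=p^{-|A_0|}T_{A_0}^*OT_{A_0},\qquad Z^O(\Lambda)=\langle\Phi|K^O\otimes K_{\Lambda\setminus A_0}|\Phi\rangle,\qquad\langle O\rangle_\Lambda=\frac{Z^O(\Lambda)}{Z(\Lambda)}.$$
Then $\langle O\rangle_V=\langle O\rangle$. Since $-K_{A_0}\preceq K^O\preceq K_{A_0}$, we also have $|\langle O\rangle_\Lambda|\le1$. Define $w_O(S)=\langle\Phi|K^O\otimes X_{S\setminus A_0}|\Phi\rangle$ if $S\supseteq A_0$, and $w_O(S)=0$ otherwise. The same splitting as before shows that (3.1) holds for $A=A_0$, with $Z^O(\Lambda)$ on the left and $w_O$ in place of $w$.

### 3.2 The Two Inputs

Given $\ell,L>0$, define
$$\operatorname{cost}(S)=\ell|S|+L|\partial S|,\qquad\operatorname{cost}(\pi)=\sum_j\operatorname{cost}(S_j).$$

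**Definition 3.1.** The network has *decay $(\ell,L)$* if $\mathbb E|w(S)|^2\le e^{-2\operatorname{cost}(S)}$ for all $S$. A truncation $\mathcal T$ is *$(\sigma,\ell)$-stable* if every nonempty $\pi\in\mathcal T$ satisfies
$$\mathbb E\bigl[\,|\hat\rho_\pi|^\sigma\ \big|\ \text{tensors outside }A_\pi\bigr]\le e^{\sigma\ell|A_\pi|/8},$$
and the empty path satisfies the same bound with an extra factor $2^{|A_0|}$.

**Proposition 3.2 (Proved in Section 4).**

*(a) A network with bias at least $\lambda>1$ has decay $(\log\lambda,\frac14\log d)$.*

*(b) A random PEPS on a graph of maximum degree $\Delta$ has decay $(\ell,L)$ whenever*
$$0<\ell\le\tfrac12\log p,\qquad L=\tfrac12\log D+\tfrac1\Delta\bigl(\tfrac12\log p-\ell\bigr).$$

*(c) In the setting of (b), $\mathbb E|w_O(S)|^2\le(pD)^{4\Delta|A_0|}e^{-2\operatorname{cost}(S)}$.*

**Proposition 3.3 (Proved in Section 5).** *In both ensembles, every $Z(\Lambda)$ is almost surely nonzero. In addition:*

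*(a) For every $\ell>0$ there is $\sigma\in(0,\frac12]$ such that every truncation of every biased network is $(\sigma,\ell)$-stable.*

*(b) There is a universal $\ell_*$ such that every truncation of every random PEPS is $(\frac14,\ell_*)$-stable.*

*(c) For a random PEPS with $p\ge2$ and $pD\ge25$, every $\mathcal T_B$ is $(\frac12,\frac12\log2)$-stable.*

### 3.3 Summing over Paths

Fix $\ell>0$ and $\sigma\in(0,\frac12]$, and set
$$s=\sigma/4,\qquad\vartheta=s\ell/4,\qquad a=e^{-\vartheta}.$$
Choose $L_0=L_0(\ell,\sigma)\ge\ell$ so that $e^{-sL_0/4}\le\min(\vartheta,1)(1-a)$. For $L\ge L_0$, (3.2) gives
$$|A_{j+1}|\le\operatorname{cost}(S_j)/\ell.\tag{3.6}$$

**Lemma 3.4.** *If $L\ge L_0$, then $\sum_\pi e^{-s\operatorname{cost}(\pi)/2}\le e^{(1+\vartheta)|A_0|}$, where the sum is over all paths.*

*Proof.* Let $F(\Lambda,A)$ denote this sum for the root $(\Lambda,A)$, with $F(\Lambda,\emptyset)=1$. We show by induction on $|\Lambda|$ that $F(\Lambda,A)\le e^{\vartheta|A|}$ when $\Lambda\ne V$.

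Put $b=e^{-sL/4}$. Split off the first set $S$ of the path. By induction and (3.6), the sum over the rest of the path is at most $e^{s\operatorname{cost}(S)/4}$. Thus
$$F(\Lambda,A)\le\sum_{S\in\mathcal S(\Lambda,A)}a^{|S|}b^{|\partial S|}\le\prod_{v\in A}\Bigl(1+\sum_{v\in\gamma\subseteq\Lambda}a^{|\gamma|}b^{|\partial\gamma|}\Bigr),$$
where $\gamma$ ranges over connected sets. The second inequality assigns each component of $S$ to its first vertex in $A$.

Since $G$ is connected, every $\gamma\ne V$ has a boundary edge, so $b^{|\partial\gamma|}\le\vartheta(1-a)^{|\partial\gamma|}$. By Lemma 2.2, these sets contribute at most $\vartheta$ to each inner sum. This completes the induction. If $\Lambda=V$, the same calculation applies, and the additional set $\gamma=V$ adds at most $1$ to each inner sum. ∎

### 3.4 Proof of the Locality Estimate

We write $\rho_0$ and $\hat\rho_0$ for the values at the empty path.

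**Proposition 3.5 (Locality).** *Suppose that the network has decay $(\ell,L)$ with $L\ge L_0(\ell,\sigma)$. Suppose also that $\mathcal T$ and the full tree are $(\sigma,\ell)$-stable, and that every exit path of $\mathcal T$ has cost at least $m$. Then*
$$\mathbb E\,|\hat\rho_0/\rho_0-1|^s\le C^{|A_0|}e^{-sm/4},\qquad C=C(\ell,\sigma).\tag{3.7}$$
*For a PEPS with $(\ell,L)$ as in Proposition 3.2(b) and $\Lambda_0=V$, let $\hat O=\hat\rho_0\sum_{(S)\in\mathcal T}w_O(S)\hat\rho_{(S)}$. Then*
$$\mathbb E\,|\hat O-\langle O\rangle|^s\le(pD)^{C|A_0|}e^{-sm/4},\qquad C=C(\ell,\sigma,\Delta).\tag{3.8}$$
*If $\mathcal T=\mathcal T_B$, then $\hat O=\langle O\rangle_B$.*

*Proof.* Let $w_0$ be $w$ or $w_O$. In either case $w_0(S)$ depends only on the tensors in $S$, and $\mathbb E|w_0(S)|^2\le M^2e^{-2\operatorname{cost}(S)}$, with $M=1$ or $M=(pD)^{2\Delta|A_0|}$ respectively. Put
$$Q=w_0(\emptyset)+\sum_{(S)}w_0(S)\rho_{(S)},\qquad\hat Q=w_0(\emptyset)+\sum_{(S)\in\mathcal T}w_0(S)\hat\rho_{(S)},$$
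where the sums are over paths of length one. We will show that
$$\mathbb E\,|\hat\rho_0(Q-\hat Q)|^s\le M^sC^{|A_0|}e^{-sm/4}.\tag{3.9}$$

By (3.3) and (3.4), every $\pi\in\mathcal T$ satisfies
$$\rho_\pi-\hat\rho_\pi=-\rho_\pi\hat\rho_\pi\Bigl(\sum_{\pi S\in\mathcal T}w(S)(\rho_{\pi S}-\hat\rho_{\pi S})+\sum_{\pi S\notin\mathcal T}w(S)\rho_{\pi S}\Bigr).$$
Iterating this identity down the tree gives
$$\hat\rho_0(Q-\hat Q)=\sum_{\substack{\pi=(S_0,\dots,S_k)\\ \text{exit path}}}(-1)^k\,w_0(S_0)\prod_{j=1}^kw(S_j)\ \prod_{j=0}^k\hat\rho_j\ \prod_{j=1}^{k+1}\rho_j,\tag{3.10}$$
where $\rho_j$ and $\hat\rho_j$ refer to the prefix of $\pi$ of length $j$.

Fix an exit path. Split its term into four factors: the weights with even index, the weights with odd index, the product of the $\hat\rho_j$, and the product of the $\rho_j$. We apply Hölder's inequality with four equal exponents, so we need the moment of order $4s=\sigma$ of each factor.

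Weights whose indices have the same parity depend on disjoint sets of tensors, so they are independent. As $\sigma\le2$, their second moments bound the joint contribution of the first two factors by $M^se^{-s\operatorname{cost}(\pi)}$.

For the third factor, note that $\hat\rho_{j'}$ does not depend on the tensors in $A_j$ when $j'>j$. We integrate over the tensors in $A_0,A_1,\dots$ in turn. Stability and (3.6) give
$$\mathbb E\prod_{j=0}^k|\hat\rho_j|^\sigma\le2^{|A_0|}\exp\Bigl(\frac{\sigma\ell}8\sum_{j=0}^k|A_j|\Bigr)\le C^{|A_0|}e^{\sigma\operatorname{cost}(\pi)/8}.$$
In the same way, $\mathbb E\prod_{j=1}^{k+1}|\rho_j|^\sigma\le e^{\sigma\operatorname{cost}(\pi)/8}$.

Hence the $s$-th absolute moment of the term is at most
$$M^sC^{|A_0|}e^{-3s\operatorname{cost}(\pi)/4}\le M^sC^{|A_0|}e^{-sm/4}\,e^{-s\operatorname{cost}(\pi)/2}.$$
Summing over $\pi$ with Lemma 3.4 proves (3.9).

For $w_0=w$ we have $Q=1/\rho_0$ and $\hat Q=1/\hat\rho_0$, which gives (3.7). For $w_0=w_O$, the observable version of (3.1) gives $Q=\langle O\rangle/\rho_0$. Therefore
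$$\hat O-\langle O\rangle=-\hat\rho_0(Q-\hat Q)+\langle O\rangle(\hat\rho_0/\rho_0-1),$$
and (3.8) follows. Finally, for $\mathcal T_B$, (3.5) and the observable version of (3.1) with $\Lambda=B$ give $\hat Q=Z^O(B)/Z(B\setminus A_0)$. So $\hat O=\langle O\rangle_B$. ∎

## 4 Bounds on Second Moments

*Proof of Proposition 3.2.* (a) Let $\alpha,\alpha'$ be independent uniform labelings. Averaging over the tensors first gives
$$\mathbb E|w(S)|^2=\prod_{v\in S}|\mu_v|^{-2}\cdot\mathbb P(\alpha_v=\alpha'_v\text{ for all }v\in S).$$
The number of edges meeting $S$ is $\frac12\sum_{v\in S}\deg(v)+\frac12|\partial S|$. Hence
$$\mathbb E|w(S)|^2=d^{-|\partial S|/2}\prod_{v\in S}\bigl(|\mu_v|^2d^{\deg(v)/2}\bigr)^{-1}\le\lambda^{-2|S|}d^{-|\partial S|/2}.$$
Weights of distinct sets are orthogonal, so this also proves (2.2).

(b) A standard complex Gaussian vector $g$ satisfies $\mathbb E[gg^*\otimes gg^*]=I+\mathsf F$, where $\mathsf F$ swaps the two tensor factors. The matrix $K_v$ is an average of $p$ independent copies of $gg^*$, so $\mathbb E[X_v\otimes X_v]=\mathsf F/p$. Consequently, for every Hermitian $H$ on the legs of a set $U$,
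$$\mathbb E\bigl(\operatorname{tr}HX_U\bigr)^2=p^{-|U|}\operatorname{tr}H^2.\tag{4.1}$$
Let $\Phi_U$ be the reduced state of $\Phi$ on these legs. It is pure on the edges inside $U$ and maximally mixed on the remaining legs. It is therefore $D^{-|\partial U|}$ times a projection of rank $D^{|\partial U|}$.

Taking $H=\Phi_S$ gives $\mathbb E\,w(S)^2=p^{-|S|}D^{-|\partial S|}$. Since $|\partial S|\le\Delta|S|$, this is at most $e^{-2\operatorname{cost}(S)}$.

(c) Let $S\supseteq A_0$ and $U=S\setminus A_0$, and condition on the tensors in $A_0$. Then $w_O(S)=\operatorname{tr}HX_U$, where $H$ is the partial trace of $K^O|\Phi\rangle\langle\Phi|$ onto the legs of $U$. The operator $K^O$ acts only on legs that are traced out, so
$$-\|K^O\|\Phi_U\preceq H\preceq\|K^O\|\Phi_U.$$
This gives $\operatorname{tr}H^2\le\|K^O\|^2D^{-|\partial U|}$.

Next, $\|K^O\|\le\prod_{v\in A_0}\operatorname{tr}K_v$ and $\mathbb E(\operatorname{tr}K_v)^2\le2D^{2\Delta}$. Also $|\partial U|\ge|\partial S|-\Delta|A_0|$. By (4.1),
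$$\mathbb E\,w_O(S)^2\le(2pD^{3\Delta})^{|A_0|}\,p^{-|S|}D^{-|\partial S|}.$$
The claim follows because $p\ge2$ in the setting of (b). ∎

## 5 Small Values and Zeros

### 5.1 One Tensor at a Time

We begin with an exponential form of Jensen's formula for linear polynomials.

**Lemma 5.1.** *There is a universal $C_0$ with the following property. Let $x,y\in\mathbb C$ be not both zero, let $\theta$ be uniform on $[0,2\pi]$, and put*
$$Y=\log|x+ye^{i\theta}|-\log\max(|x|,|y|).$$
*Then $\mathbb EY=0$ and $\mathbb EY^2\le C_0$. For $0<\sigma\le\frac12$,*
$$\mathbb E|x+ye^{i\theta}|^{-\sigma}\le e^{C_0\sigma^2}|x|^{-\sigma}.$$

*Proof.* The variable $Y$ has the law of $\log|1+te^{i\theta}|$ for some $t\in[0,1]$. Theorem 2.1 gives $\mathbb EY=0$. Since $|\sin\theta|\le|1+te^{i\theta}|\le2$, the quantity $\mathbb E[Y^2e^{|Y|/2}]$ is bounded by a universal constant $C_0$. Now take expectations in
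$$e^{-\sigma Y}\le1-\sigma Y+\sigma^2Y^2e^{|Y|/2}.\qquad∎$$

*Proof of Proposition 3.3(a), (b), and of nonvanishing.* Let $f$ be an affine function of one tensor $X_v$, with $f(0)\ne0$. In the PEPS case, take $f$ to be real-valued. We claim that
$$\mathbb E|f(X_v)|^{-\sigma}\le e^{\sigma\ell/8}|f(0)|^{-\sigma}\tag{5.1}$$
for suitable parameters.

In a biased network, $X_v$ has the same law as $e^{i\theta}X_v$. So Lemma 5.1 gives (5.1) with $\sigma=\min(\frac12,\ell/(8C_0))$.

In a PEPS, $f(X_v)$ is a real polynomial of degree at most two in independent Gaussians, and its mean is $f(0)$. The Carbery–Wright inequality [CW01] states that every nonzero such polynomial $P$ satisfies $\mathbb P(|P|\le t\,\mathbb E|P|)\le C\sqrt t$ for all $t>0$, with $C$ universal. Integrating this bound gives
$$\mathbb E|P|^{-1/4}\le C_1(\mathbb E|P|)^{-1/4}\le C_1|\mathbb EP|^{-1/4}$$
for a universal $C_1>1$. This is (5.1) with $\sigma=\frac14$ and $\ell=\ell_*:=32\log C_1$.

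Now let $F$ be affine in each of $X_{u_1},\dots,X_{u_q}$, with coefficients that depend only on the other tensors. Suppose $F=1$ when these $q$ variables vanish. Let $F_i$ be $F$ with $X_{u_{i+1}},\dots,X_{u_q}$ set to zero. Then $F_i$ is affine in $X_{u_i}$, with constant term $F_{i-1}$. Applying (5.1) for $i=q,\dots,1$ yields
$$\mathbb E\bigl[\,|F|^{-\sigma}\ \big|\ \text{other tensors}\bigr]\le e^{\sigma\ell q/8}.\tag{5.2}$$

Taking $F=Z(\Lambda)$ shows that $Z(\Lambda)\ne0$ almost surely.

For stability, take $F$ to be the right side of (3.4), as a function of the tensors in $A_\pi$. The coefficients $\hat\rho_{\pi S}$ do not depend on these tensors. They are almost surely finite by induction from the leaves, and they are real for a PEPS. Every set $S$ in the sum meets $A_\pi$, so $F=1$ when these variables vanish. Thus (5.2) is the required bound. ∎

### 5.2 Positivity

For small $p$, the constant $\ell_*$ is too large to be useful. We do better by choosing the order in which the tensors are inserted.

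**Lemma 5.2.** *Consider a random PEPS with $p\ge2$, and let $u\notin U\subseteq V$. Conditionally on the tensors in $U$, the expectation of $Z(U)/Z(U\cup\{u\})$ is at most $2$. If $u$ has a neighbor outside $U$, it is at most $pD/(pD-1)$.*

*Proof.* We have $Z(U\cup\{u\})/Z(U)=\operatorname{tr}\tau K_u$, where $\tau$ is the reduced state on the legs of $u$ of the unit vector $K_U^{1/2}\Phi/\sqrt{Z(U)}$. Diagonalizing $\tau$ shows that $\operatorname{tr}\tau K_u$ is a convex combination of variables $\Gamma/p$, where $\Gamma$ has the Gamma law of shape $p$. Since $x\mapsto1/x$ is convex on $(0,\infty)$, the expected reciprocal is at most $\mathbb E[p/\Gamma]=p/(p-1)\le2$.

Suppose $u$ has a neighbor $u'\notin U$. Then $K_U$ acts on neither leg of the edge $uu'$, so $\tau=(I/D)\otimes\tau'$ for a density matrix $\tau'$. The eigenvalues of $\tau$ therefore come in groups of $D$, and the same argument applies with shape $pD$. ∎

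*Proof of Proposition 3.3(c).* By (3.5), $\hat\rho_\pi$ is a product of ratios as in Lemma 5.2. They are obtained by adding the vertices of $A_\pi\cap B$ to $(\Lambda_\pi\setminus A_\pi)\cap B$, in any order we like. For the empty path, successive conditioning gives the bound $2^{|A_0|}$.

Let $\pi=(S_0,\dots,S_{k-1})$ be nonempty, and let $u\in A_\pi=A_k$. Then $u\in S_{k-1}^+$, and every component of $S_{k-1}$ meets $A_{k-1}$. So there is a walk from $u$ to $A_{k-1}$ whose vertices after $u$ lie in $S_{k-1}$. By (3.2), this walk stays in $A_k$ until it first reaches $A_{k-1}$, which lies outside $\Lambda_k$.

Let $h(u)$ be the length of the shortest walk from $u$ that stays in $A_k$ until it leaves $\Lambda_k$. Add the vertices in order of decreasing $h$. Each one then has a neighbor that is absent when it is added. By Lemma 5.2 and successive conditioning, the conditional expectation of $\hat\rho_\pi$ is at most $e^{|A_\pi|/(pD-1)}$.

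Finally, $1/(pD-1)\le\frac1{24}<\frac18\cdot\frac12\log2$. The bounds for $\sigma=\frac12$ follow by Cauchy–Schwarz. ∎

### 5.3 Proof of Theorem 1.5

For $t>0$, put $J(t)=\mathbb E_\theta\log|Z(te^{i\theta})|$. By Theorem 2.1, for $0<t<r$,
$$J(r)-J(t)\le\log(r/t)\cdot\#\{\omega:Z(\omega)=0,\ |\omega|<r\}.\tag{5.3}$$
All the logarithms below are square integrable, by (2.2) and (5.2).

We first bound the means. Fix $z$ with $|z|=r$, and insert the tensors one at a time. Inserting $v$ multiplies the partition function by
$$1+zd\sum_{y\in[d]^4}\nu(y)W_v(y),$$
where the complex numbers $\nu(y)$ depend on the earlier tensors and sum to $1$. By Cauchy–Schwarz, $\|\nu\|_2\ge d^{-2}$. Conditionally, the multiplier therefore has the law of $1+\beta g$, with $g$ a standard complex Gaussian and $\beta\ge r/d$. Lemma 5.1 gives
$$\mathbb EJ(r)\ge n\psi,\qquad\psi:=\mathbb E\log\max(1,r|g|/d)>0.$$
On the other hand, (2.2) gives $\mathbb E|Z(z)|^2\le(1+|z|^2)^n$, so $\mathbb EJ(t)\le nt^2/2$. With $t=\min(\sqrt\psi,r/2)$, we get $\mathbb E[J(r)-J(t)]\ge n\psi/2$.

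Next we bound the variances. Given all the tensors but one, $Z(z)$ has the law of $x+\beta g$ for some $x$ and $\beta$. By Lemma 5.1, $\log|x+\beta g|$ is within $\sqrt{C_0}$ in $L^2$ of $\log\max(|x|,\beta|g|)$. The latter is a $1$-Lipschitz function of $\log|g|$. So the conditional variance is bounded by a universal constant.

The Efron–Stein inequality now gives $\operatorname{Var}\log|Z(z)|\le Cn$ for every $z$. Averaging over $\theta$ gives $\operatorname{Var}J(r)\le Cn$ and $\operatorname{Var}J(t)\le Cn$. By Chebyshev's inequality, $J(r)-J(t)\ge n\psi/4$ with probability $1-O(1/n)$. Then (5.3) finishes the proof. ∎

## 6 Algorithms

Order the vertices as $v_1,\dots,v_n$ and put $V_i=\{v_1,\dots,v_i\}$. Then
$$Z(V)^{-1}=\prod_{i=1}^n\rho(V_i,\{v_i\}).$$
To contract the network, we replace each factor by the value $\hat\rho_0$ of a truncation whose exit paths cost at least
$$m=C\log\bigl(2n/(\eta\delta)\bigr).$$
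For $C$ large, (3.7) and Markov's inequality show that each factor has relative error above $\eta/(4n)$ with probability at most $\delta/n$. The resulting estimate of $Z(V)$ then has relative error at most $\eta$, with probability at least $1-\delta$.

For a $k$-site observable we output $\hat O$. By (3.8), it suffices to take $m=C\log(2/(\eta\delta))+Ck\log(pD)$.

It remains to choose truncations that can be evaluated quickly.

### 6.1 Truncating by Distance

**Lemma 6.1.** *Let $B$ be the set of vertices within distance $r$ of $A_0$. Every exit path of $\mathcal T_B$ has cost at least $\ell r$. On the square lattice, it has cost at least $\min(Lr/2,\ell n/2)$.*

*Proof.* Let $(S_0,\dots,S_k)$ be an exit path, and let $\gamma_k$ be a component of $S_k$ that is not contained in $B$. Each component of $S_j$ meets $A_j$, and $A_j\subseteq S_{j-1}^+$ for $j\ge1$. Working backwards, we find components $\gamma_j$ of $S_j$ such that consecutive ones are within distance $1$ and $\gamma_0$ meets $A_0$. With diameters measured in $G$, it follows that
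$$\sum_j(\operatorname{diam}\gamma_j+1)\ge r.$$
Since $|\gamma|\ge\operatorname{diam}\gamma+1$ for connected $\gamma$, the first claim follows.

On the square lattice, we are done if some $|\gamma_j|\ge n/2$. It therefore suffices to show that $|\partial\gamma|\ge(\operatorname{diam}\gamma+1)/2$ for connected $\gamma$ with $|\gamma|<n/2$. Every row or column that $\gamma$ meets but does not fill contains a boundary edge. There are three cases.

- If $\gamma$ fills no row and no column, then $|\partial\gamma|$ is at least the number of rows and columns it meets. This number exceeds $\operatorname{diam}\gamma$.
- If $\gamma$ fills a row but no column, or the reverse, then $|\partial\gamma|\ge N$.
- If $\gamma$ fills both a row and a column, then it meets all rows and columns and fills fewer than half of each. Again $|\partial\gamma|\ge N$.

Since $\operatorname{diam}\gamma+1\le2N$, the claim holds in each case. ∎

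*Proof of Theorems 1.1 and 1.2.* For a PEPS, take $\sigma=\frac12$ and $\ell=\frac12\log2$. Proposition 3.2(b) gives $L\ge\frac18\log(pD/2)$. Choose $K\ge25$ large enough that $L\ge L_0$. Proposition 3.3(c) then gives the stability of every $\mathcal T_B$, including the full tree.

For a biased network, take $\ell=\log\lambda$, $L=\frac14\log d$, and $\sigma$ from Proposition 3.3(a). Choose $d_0$ large enough that $L\ge L_0$.

Write $q=pD$ in the first case and $q=d$ in the second. In both cases $L\ge c\log q$.

Suppose first that $m\le\ell n/2$. Use $\mathcal T_B$ with radius $r=\lceil2m/L\rceil$. By Lemma 6.1, its exit paths cost at least $m$. By (3.5), $\hat\rho_0$ is a ratio of two partition functions on subsets of $B$. Contracting such a network row by row keeps only $O(r+1)$ legs open at any time. The time needed is
$$n^{O(1)}q^{O(r+1)}=(nq)^{O(1)}e^{O(m)}.$$
For an observable, $B$ is a union of $k$ balls and $O$ is a combination of $p^{2k}$ product operators. So $\hat O=\langle O\rangle_B$ can be computed within the same bound, with constants depending on $k$.

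If $m>\ell n/2$, contract the whole network exactly, row by row. Since $q\le2^{\sqrt n}$, this takes time $q^{O(\sqrt n)}=e^{O(n)}=e^{O(m)}$. ∎

### 6.2 Truncating by Cost

On a general graph, a ball of logarithmic radius may be too large to contract. We evaluate the recursion directly instead.

*Proof of Theorem 1.3.* For (a), use the same parameters as above. For (b), take $\sigma=\frac14$ and $\ell=\ell_*$. Choose $p_0(\Delta)$ so that Proposition 3.2(b) applies with $L\ge L_0$. In both cases every truncation is stable, by Proposition 3.3(a) and (b).

Let $\mathcal T$ consist of the paths of cost at most $m$. Its exit paths cost more than $m$, and Lemma 3.4 gives $|\mathcal T|\le C^{|A_0|}e^{sm/2}$.

Each nonempty $\pi\in\mathcal T$ has $|A_\pi|\le m/\ell$ by (3.6), and each child $\pi S\in\mathcal T$ has $|S|\le m/\ell$. To list the candidate sets $S$, decide membership first for the vertices of $A_\pi$, and then repeatedly for the neighbors of accepted vertices. Abandon a branch when it accepts more than $m/\ell$ vertices. Each branch makes at most $|A_\pi|+\Delta m/\ell+1$ binary decisions.

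The weights $w(S)$ and $w_O(S)$ can be computed by direct summation in time $e^{O(|S|)}$, since the dimensions and $\Delta$ are fixed. So (3.4) can be evaluated on all of $\mathcal T$ in time $n^{O(1)}e^{O(m)}$. ∎

### 6.3 Proof of Theorem 1.4

Take $\sigma=\frac12$ and $\ell=\frac12\log2$. Choose $K\ge25$ large enough, in terms of $\Delta$, that $L\ge L_0$.

Let $B_1$ and $B_2$ be the neighborhoods of radius $r'=\lfloor r/2\rfloor-1$ of the two supports. They lie at distance at least $2$, so the reduced state of $\Phi$ on their union is a product state. Hence
$$\langle O_1O_2\rangle_{B_1\cup B_2}=\langle O_1\rangle_{B_1}\langle O_2\rangle_{B_2}.$$

Apply (3.8) and Lemma 6.1 to the three pairs $(O_1,B_1)$, $(O_2,B_2)$ and $(O_1O_2,B_1\cup B_2)$. Each difference $|\langle O\rangle-\langle O\rangle_B|$ is at most $2$. Its mean is therefore at most twice its $s$-th moment, which is at most $(pD)^{Ck}e^{-s\ell r'/4}$. All the expectation values involved lie in $[-1,1]$, so the triangle inequality gives the first claim.

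On the square lattice, use the second bound of Lemma 6.1 together with $L\ge c\log(pD)$. ∎

## 7 Discussion and Future Directions

We have not tried to optimize $K$, and our proof makes it large. The prediction of [GSH+24] has no exceptional dimensions.

**Open Problem 1 (Small dimensions).** Extend Theorem 1.1 to the finitely many remaining pairs with $p\ge2$, in particular to $p=D=2$.

Our argument uses independence between sites, both for the second moments and for the bounds on small values.

**Open Problem 2 (Translation invariance).** Prove Theorems 1.1 and 1.4 when a single random tensor with $p=2$ is repeated at every site.

Finally, our results cover only one side of the predicted transition.

**Open Problem 3 (Below the threshold).** For constant $d$ and $\lambda<1$, is approximate contraction as hard as it is for networks with no bias?
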